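\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theor}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\ep}{\epsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Ga}{\Gamma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wick}[1]{\,{:}#1{:}\,}
\newcommand{\prf}{\noindent{\bf Proof :} }
\newcommand{\eop}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{Bosonic Perturbation Theory at Large Order:\\
the Lipatov Formula for $\phi^4_2$ and $\phi^4_3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Lipatov formula for the massive $O(N)$ $\phi^4$ theory in two and three dimensions, in infinite volume and without ultraviolet cutoff. The $n$-th renormalized coefficient of the pressure, or of a connected Green's function, is asymptotic to a constant times $n!\,a^n n^b$, where $a$, $b$ and the constant are those predicted by the instanton calculation. Earlier rigorous results in these dimensions determine only $a$.
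\end{abstract}

\section{Introduction}

The pressure and the connected Green's functions of a field theory have a thermodynamic limit, and perturbation theory writes each of them as a series $\sum_n(-\lambda)^nc_n$ over connected graphs. For Bosons this series diverges \cite{J,CR}. This is why their construction needs cluster and Mayer expansions, or a substitute such as the monocluster expansion of Abdesselam, Magnen and Rivasseau \cite{AMR} or the loop vertex expansion \cite{MR2}. Constructive methods show that the series of $\phi^4_2$ and $\phi^4_3$ are Borel summable, with $|c_n|\le K^nn!$ for some $K$ \cite{EMS,MS}. They do not tell how large $c_n$ really is.

Following Bender and Wu \cite{BW}, Lipatov \cite{L} and Br\'ezin, Le Guillou and Zinn-Justin \cite{BLZ} answered this question by a formal saddle point method. They found $c_n\simeq{\rm const}\cdot n!\,a^nn^b$, where $a$ comes from the action of an instanton, $b$ from its zero modes, and the constant from a determinant, computed in two and three dimensions in \cite{BP}. This prediction underlies the resummations which give the critical exponents in three dimensions \cite{LZ}.

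For the anharmonic oscillator the formula was proved by Harrell and Simon \cite{HS}. In field theory the number $a$, which fixes the radius of convergence of the Borel transform, was obtained by Spencer \cite{Sp} on the lattice, by Breen \cite{Br} for $\phi^4_2$ and by Magnen and Rivasseau \cite{MR1} for $\phi^4_3$; see also \cite{FR}. These results do not see factors $e^{o(n)}$, and we know of no proof of the rest of the formula. There are two obstacles.

Firstly, a connected function in infinite volume is not a functional integral, and a small change in each of the $2n$ propagators of a graph is fatal unless it is $o(1/n)$. Secondly, in three dimensions the interaction is not a random variable, and the counterterms destroy the positivity of the amplitudes.

In this paper we prove the complete formula. We squeeze $c_n$ between two ordinary integrals whose cutoffs depend on $n$. The main tool is an inequality, valid graph by graph, which dominates the exact propagator by a propagator with momentum cutoff $\kappa$, at a price of about $\kappa^{-2}$ per line. The price is negligible if $\kappa\gg n^{1/2}$. On the other hand the Laplace method works, with no counterterm beyond Wick ordering, as long as $\kappa\ll n$. We take $\kappa=n^{3/5}$, and need no cluster or phase space expansion.

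The comparison of positive amplitudes with finite volume ones goes back to \cite{Sp,Br}, and the treatment of graphs with divergent subgraphs as rare corrections to \cite{CR,MR1}. H\"older's inequality is a known route to power counting \cite{AB}. The Laplace method for a fixed Gaussian measure with a manifold of maxima is in \cite{ER}. We make it uniform in the cutoffs by a stability argument of the type of \cite{BE}, and by Borell's isoperimetric method for tail bounds \cite{Bo}.

We do not obtain the corrections in $1/n$, and we say nothing about four dimensions, where renormalons are expected to compete with the instanton. For a review of that case see \cite{R}.

\section{The Model}

Let $d=2$ or $3$, and let $G_t(x)=(4\pi t)^{-d/2}e^{-x^2/4t}$. The field $\phi$ takes values in $\RR^N$, $N\ge1$, and each component has covariance
\begin{equation}
C=(1-\Delta)^{-1}=\int_0^\infty e^{-t}G_t\,dt .
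\end{equation}
The interaction is $\lambda\int\wick{|\phi|^4}$. For $d=3$ we add the usual mass counterterm $16(N+2)\lambda^2(\int C^3+\mu)\int\wick{|\phi|^2}$, with an arbitrary finite part $\mu\in\RR$.

We fix $p\ge0$ and test functions $f_1,\ldots,f_{2p}$ in $C_c^\infty(\RR^d;\RR^N)$. We also allow any $f_i$ with $i\ge2$ to be constant, which puts that leg at zero momentum.

A \underline{graph} of order $n$ is a pairing of the $4n$ half-lines of $n$ labeled vertices and of $2p$ external legs, in which no line joins a vertex to itself. Its amplitude has a factor $C$ for each internal line and $C*f_i$ for each external line. It is summed over the $O(N)$ indices and integrated over the positions of the vertices in $\RR^d$, one of them being fixed if $p=0$.

A \underline{sunset} is a pair of vertices joined by exactly three lines. In the renormalized amplitude the factor $C^3$ of each sunset is replaced by $\Sigma$, where $\Sigma=C^3$ for $d=2$, and
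\begin{equation}
\hat\Sigma(q)=\int C(x)^3(\cos q\!\cdot\!x-1)\,dx-\mu\qquad\text{for }d=3 .
\end{equation}
For $n\ge4$ we let $c_n$ be $1/n!$ times the sum of the renormalized amplitudes of all connected graphs of order $n$. Thus $(-1)^nc_n$ is the coefficient of $\lambda^n$ in the pressure if $p=0$, and in the connected Schwinger function $S^c(f_1,\ldots,f_{2p})$ if $p\ge1$.

We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the scalar product and norm of $H^1$, so that $\|w\|^2=\int|\nabla w|^2+|w|^2$. The instanton is the positive solution $Q\in H^1(\RR^d)$ of $(1-\Delta)Q=Q^3$. We use three classical facts.

(Q1) $Q$ is unique up to translations, and we center it at $0$. It is radial and smooth, and decays exponentially with all its derivatives \cite{Kw}.

(Q2) Let $I=\int Q^4=\|Q\|^2$. Then $\int w^4\le I^{-1}\|w\|^4$ for all $w$. If $\|w_j\|^2\to I$ and $\int w_j^4\to I$, then a subsequence converges in $H^1$, after translations, to $\pm Q$ \cite{Li,Kw}.

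(Q3) The kernel of $1-\Delta-3Q^2$ is spanned by $\partial_1Q,\ldots,\partial_dQ$ \cite{W,Kw}.

We set
\begin{equation}
u=2Q/\sqrt I,\qquad a=\int u^4=16/I,\qquad \beta=\|\partial_1u\|^2 .
\end{equation}
By (Q2), $J(w)=\log\int w^4-\frac12\|w\|^2$ attains its maximum $J_*=\log a-2$ at $u$, and $a(1-\Delta)u=4u^3$.

Let $T$ be the Hilbert-Schmidt operator on $H^1(\RR^d)$ with $\la v,Tv\ra=3\int Q^2v^2$. We have $TQ=3Q$, and the second variation of $J$ shows that $T\le1$ on $Q^\perp$. By (Q3) the eigenvalues of $T$ are therefore $\mu_0=3$, $\mu_1=\cdots=\mu_d=1$, and $1>\mu_{d+1}\ge\cdots>0$. The longitudinal and transverse determinants are
\begin{equation}
\cD_L=2e^{3+d}\prod_{j>d}(1-\mu_j)e^{\mu_j},\qquad
\cD_T=e\prod_{j\ge1}(1-\mu_j/3)e^{\mu_j/3},
\end{equation}
and we let
\begin{equation}
B=\frac1{2\pi}\Big(\frac\beta{2\pi}\Big)^{d/2}\Big(\frac2\pi\Big)^{(N-1)/2}\cD_L^{-1/2}\,\cD_T^{-(N-1)/2}.
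\end{equation}
Finally $\cW=|S^{N-1}|$ if $p=0$, and otherwise
\begin{equation}
\cW=\int_{\RR^d}db\int_{S^{N-1}}d\mathbf e\ \prod_{i=1}^{2p}\int u(x-b)\,\mathbf e\cdot f_i(x)\,dx .
\end{equation}
Here $d\mathbf e$ is the surface measure, or the counting measure if $N=1$.

\begin{theor}
Let $\nu=d+N-1$. As $n\to\infty$,
\begin{equation}
c_n=B\;n!\;a^n\;n^{p+\nu/2-1}\,\big(\cW+o(1)\big).
\end{equation}
\end{theor}

In particular the result does not depend on $\mu$. If $\cW\ne0$, the series alternates from some order on, and its Borel transform diverges like $(1+at)^{-p-\nu/2}$ as $t$ decreases to $-1/a$.

As a check on the constant, evaluate the formula at $d=N=1$, $p=0$. There $a=3$, $\beta=12/5$, $\mu_j=6/((j+1)(j+2))$ and $\cD_L=e^6/5$. Hence $B\cW=e^{-3}\sqrt{6/\pi^3}$, which is the constant of Bender and Wu times the factor $e^{-3}$ due to Wick ordering.

Below, $K$ and $c$ denote large and small positive constants independent of the order. They may change from line to line, unlike the numbered constants.

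\section{The graph inequalities}

By multilinearity we assume that each $f_i$ is a nonnegative, nonzero function times a coordinate vector. All index sums are then nonnegative, and so is every amplitude built from nonnegative propagators.

We first get rid of the sunsets. Let
\begin{equation}
D=\int_1^\infty e^{-t/8}G_t\,dt,\qquad\text{so that}\qquad D(x)\ge c\,e^{-|x|/2}.
\end{equation}
A \underline{marked graph} of order $m\ge1$ is a connected pairing, in which self-lines are now allowed, together with a choice of marked lines. We require that all self-lines are marked, and that no two vertices are joined by three or more unmarked lines. Unmarked lines carry $C$ and marked lines carry $D/m$.

Let $r_m$ be $1/m!$ times the sum of the amplitudes of the marked graphs with no mark; these are just the connected graphs without sunsets when $m\ge4$. Let $r_m^*$ be the same sum over those with at least one mark.

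\begin{lemma}
For $n\ge4$,
\begin{equation}
|c_n-r_n|\le K^n+\sum_{1\le j<n/2}\big(K(n-2j)\big)^j\,r^*_{n-2j}.
\end{equation}
\end{lemma}

\prf A vertex belongs to at most one sunset, and a sunset has two outgoing half-lines. The sunsets of a graph therefore form chains. After summing over its internal pairings and indices, a chain of $i\ge1$ sunsets acts as a single line with propagator $(32(N+2)\hat\Sigma)^i\hat C^{i+1}$.

In the tube $|{\rm Im}\,q|\le\frac12$ this function is analytic, with $|\hat\Sigma|\le K\log(2+|q|)$ and $|\hat C|\le K(1+|q|^2)^{-1}$. It is thus bounded by the integrable function $K^i(1+|q|^2)^{-7/4}$. Shifting the contour, we see that its kernel is bounded in absolute value by $K_1^iD(x)$.

If every vertex lies in a sunset, the graph is a closed ring or a single chain between two external legs. Such graphs contribute at most $K^n$. Otherwise, replacing each chain by a marked line turns a graph with $j$ sunsets into a marked graph of order $m=n-2j$. The $n!/m!$ ways of labeling the vertices of the chains turn $1/n!$ into $1/m!$. Multiply the contribution of these graphs by $(2K_1m)^{-j}$, and then sum freely over the lengths of the chains. Each marked line receives at most $\sum_{i\ge1}(2m)^{-i}D\le D/m$. \eop

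We next introduce the ultraviolet cutoff $\ep=\kappa^{-2}\le1$. We set
\begin{equation}
\Ga^-=\int_\ep^\infty e^{-t}G_t\,dt,\qquad
\Ga^+=\int_\ep^\infty\Big(1+K_2\ep+K_2\frac\ep t\Big)e^{-t}G_t\,dt .
\end{equation}
Replacing $C$ by $\Ga^-$ decreases an amplitude. The next lemma goes the other way, although $\Ga^+$ is bounded and $C$ is not.

\begin{lemma}
There is a constant $K_2$ with the following property. The amplitude of any marked graph, except the unmarked vacuum graph of order three, is at most $1+K\sqrt\ep$ times the amplitude obtained by replacing $C$ by $\Ga^+$ and $D$ by $K_2D$.
\end{lemma}

\prf Let $\xi_v$ be independent random vectors with density $G_\ep$, one for each vertex. The amplitude does not change if each position $x_v$ is replaced by $x_v+\xi_v$ (if $p=0$, use translation invariance). So we may average the integrand over the $\xi_v$. In this proof $\|\cdot\|_r$ is the $L^r$ norm for this average.

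On each unmarked internal line we write
\begin{equation}
C=\Ga^-+h\cdot\ep\,G_{2\ep},
\end{equation}
which defines $h$, and we expand the product. We call a line \underline{hard} if it carries the second term. We have
\begin{equation}
0\le h(x)\le h_1(x/\sqrt\ep),\qquad h_1(y)=K\int_0^1t^{-d/2}e^{-y^2/8t}dt ,
\end{equation}
and $h_1\in L^r(\RR^d)$ for all $1\le r<3$.

On an unmarked external line we use $C*f_i\le(1+K\sqrt\ep)\,\Ga^-*f_i$. This holds because $\Ga^-=e^{-\ep}G_\ep*C$, and because the logarithm of the nonzero component of $C*f_i$ is Lipschitz.

Each term is now a product $\prod_lF_l\prod_{l\ \rm hard}h_l$. Here $F_l$ is one of $\Ga^-$, $\ep G_{2\ep}$, $D/m$, convolved with $f_i$ if $l$ is external. By H\"older's inequality its average is at most
\begin{equation}
\Big\|\prod_lF_l\Big\|_{10}\ \Big\|\prod_{l\ \rm hard}h_l\Big\|_{10/9}.
\end{equation}

$\bullet$ {\em The singular factors.} Let $e(S)$ be the number of hard lines inside a set $S$ of vertices. We have $e(S)=0$ if $|S|=1$, $e(S)\le2$ if $|S|=2$, $e(S)\le5$ if $|S|=3$, and always $e(S)\le2|S|$. Hence $3e(S)\le8(|S|-1)$ for every nonempty $S$.

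By the theorem of Nash-Williams \cite{NW}, a multigraph with at most $8(|S|-1)$ edges inside each nonempty $S$ splits into eight forests. We apply it to three copies of each hard line, and get eight forests $\mathcal F$ such that each hard line lies in exactly three of them. Therefore
\begin{equation}
\Big\|\prod_{l\ \rm hard}h_l\Big\|_{10/9}
\le\prod_{\mathcal F}\Big(\EE\prod_{l\in\mathcal F}h_l^{80/27}\Big)^{9/80}.
\end{equation}
Since $80/27<3$, we have $\sup_y\EE\,h(y+\xi_v)^{80/27}\le K$. Integrating each forest from its leaves, we obtain a factor $K$ per hard line.

$\bullet$ {\em The smooth factors.} Finner's inequality \cite{F} states that if each of a family of independent variables occurs in at most four of the nonnegative functions $X_l$, then $\EE\prod X_l\le\prod\|X_l\|_4$. It gives $\|\prod F_l\|_{10}\le\prod\|F_l\|_{40}$. If $\xi$ has density $G_s$, a Gaussian integration yields
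\begin{equation}
\|G_t(x+\xi)\|_{40}\le(1+40s/t)^{d/2}\,G_{t+40s}(x).
\end{equation}
We use this, and Minkowski's inequality, with $s=2\ep$ for internal lines and $s=\ep$ for external ones. Self-lines are constants. A factor $\Ga^-$ becomes at most $\int_\ep^\infty(1+K\ep+K\ep/t)e^{-t}G_t\,dt$, and a factor $D$ at most $KD$. A hard line, together with its constant from the first step, becomes at most
\begin{equation}
K\ep\,G_{82\ep}\le K\int_{82\ep}^{83\ep}\frac\ep t\,e^{-t}G_t\,dt .
\end{equation}

The bound is a product over lines, so we can resum the choice of the hard lines. This gives the lemma. \eop

From now on the cutoffs depend on the order $n$, which is large:
\begin{equation}
\ep=n^{-6/5},\qquad \ell=(\log n)^2,\qquad \TT=\RR^d/\ell\mathbb Z^d .
\end{equation}
Let $\Ga^*=\Ga^++K_2D/n$. We denote by $\EE^-$, $\EE^+$, $\EE^*$ the expectations for the Gaussian fields on $\TT$ whose covariances are the periodizations of $\Ga^-$, $\Ga^+$, $\Ga^*$. We set
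\begin{equation}
V=\int_\TT\wick{|\phi|^4},\qquad W=\prod_{i=1}^{2p}\phi(f_i),
\end{equation}
where a constant $f_i$ is integrated over $\TT$. For $\Ga^\pm$ the Wick ordering is the usual one. For $\Ga^*$ we lower the Wick constant by $\sigma=K_2D(0)/n$, so that self-lines have weight $\sigma$ instead of $0$. In each case the expectation of $WV^n$ is a sum of nonnegative amplitudes on $\TT$.

Cut $\TT$ into $32^d$ equal cubes, and call two cubes \underline{distant} if their closures are disjoint. Let $R_n$ be the contribution to $\EE^-[WV^n]$ of the graphs and vertex positions for which at least one of the following holds:

(i) the graph is disconnected;

(ii) it contains a sunset;

(iii) some vertex lies in a cube distant from that of vertex $1$;

(iv) $p\ge1$, and vertex $1$ lies in a cube distant from that of the origin.

\begin{lemma}
Let $\omega=\ell^d$ if $p=0$, and $\omega=1$ otherwise. Then
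\begin{equation}
(1-o(1))\big(\EE^-[WV^n]-R_n\big)\le n!\,\omega\,r_n\le(1+o(1))\,\EE^+[WV^n],
\end{equation}
and $n!\,\omega\,r_n^*\le(1+o(1))\,\EE^*[WV^n]$.
\end{lemma}

\prf For the upper bounds we apply lemma 2. We then write each position as a point of the fundamental cube plus $\ell j_v$, with $j_v\in\mathbb Z^d$. The graph is connected and is anchored by $f_1$ or by its fixed vertex. Hence the $j_v$ are determined by their differences along the internal lines and their value at the anchor. Summing these independently can only increase the result, and periodizes the propagators. Finally we add all the missing graphs.

For the lower bound, a configuration not counted in $R_n$ lifts to $\RR^d$ in such a way that all vertices, and the compact supports of the $f_i$, differ by vectors $x\in[-\ell/4,\ell/4]^d$. For such $x$ we have $|x+\ell j|\ge|x|+c\ell|j|$. Since $e^{|x|}C(x)$ decreases with $|x|$, the periodization of $\Ga^-$ at $x$ is at most $(1+e^{-c\ell})C(x)$. A leg with constant $f_i$ gives the factor $\hat\Ga^-(0)\le\hat C(0)$. It remains to note that $(1+e^{-c\ell})^{2n+p}\to1$. \eop

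\section{The uniform estimates}

In this section $\Ga$ is any of the three covariances. We let $\eta=\ep\log(1/\ep)$ for $\Ga^\pm$ and $\eta=1/n$ for $\Ga^*$. Thus $n\eta$ is bounded, and tends to $0$ for $\Ga^\pm$. Put $\alpha(q)=(1+q^2)\hat\Ga(q)$. The definitions give
\begin{equation}
|\alpha(q)-1|\le K\min\big(1,\eta(1+q^2)\big),\qquad
0\le\Ga(x)\le\frac{Ke^{-c|x|}}{|x|+\sqrt\ep}.
\label{gam}
\end{equation}

Let $\vp$ be the standard Gaussian field over $H^1(\TT;\RR^N)$, so that $\la h,\vp\ra$ has variance $\|h\|^2$. We realize our field as $\phi=A\vp$, where $A$ is the smoothing Fourier multiplier $\alpha^{1/2}$. By (\ref{gam}) and the embedding $H^{3/4}\subset L^4$, whose constant is uniform in $\ell$,
\begin{equation}
\|Aw-w\|_{L^4}\le K\eta^{1/8}\|w\|,\qquad
\|Aw-w\|_{H^s}\le K\eta\|w\|_{H^{s+2}} .
\label{A}
\end{equation}

The instantons are indexed by the $\nu$-dimensional manifold $\cM=\TT\times S^{N-1}$. For $g=(b,\mathbf e)\in\cM$ we let $U_g$ be the periodization of $u(\cdot-b)\mathbf e$. We put $g_0=(0,\mathbf e_1)$ and $U=U_{g_0}$. Periodization errors are $O(e^{-c\ell})$, which is less than $\eta$. So (\ref{A}) and the equation for $u$ give
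\begin{equation}
\begin{gathered}
\|U\|^2=4+O(\eta),\qquad \int|AU|^4=a+O(\eta),\\
\Big|4\int|AU|^2AU\cdot Av-a\la U,v\ra\Big|\le K\eta\|v\| .
\end{gathered}
\label{EL}
\end{equation}
We also have $\|U_g-U\|\ge c\min(1,{\rm dist}(g,g_0))$. Define
\begin{equation}
\begin{gathered}
\delta(w)=\min_g\|w-U_g\|,\qquad X(w)=\max\Big(\int|Aw|^4,\,e^{J_*-1}\Big),\\
J_n(w)=\log X(w)-\tfrac12\|w\|^2 .
\end{gathered}
\end{equation}

\begin{lemma}
(Stability) For each $M$ there are $c$ and $K$ such that, for $n$ large and $\|w\|\le M$,
\begin{equation}
J_n(w)\le J_*-c\,\delta(w)^2+K\eta .
\end{equation}
\end{lemma}

\prf Otherwise we find $n_j\to\infty$ and $w_j$ which violate the bound with $c=1/j$ and $K=j$. By (\ref{A}), $\liminf(\log\int|w_j|^4-\frac12\|w_j\|^2)\ge J_*$.

We first show that $\delta(w_j)\to0$. Averaging over translations, we find a fundamental cube such that the unit neighborhood of its boundary carries at most $K/\ell$ of $\|w_j\|^2$. Cutting $w_j$ off in this neighborhood gives a maximizing sequence $\tilde w_j$ on $\RR^d$. Since $|\nabla|w||\le|\nabla w|$, the sequence $|\tilde w_j|$ is maximizing too. By (Q2), after translations and extraction, it converges to $u$ in $H^1$, and $\|\tilde w_j\|\to2$.

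A further subsequence of $\tilde w_j$ then converges weakly to some $w$ with $|w|=u$. As $\|w\|\ge\|u\|=2$, the convergence is strong and $|\nabla w|=|\nabla u|$, so that $w=u\,\mathbf e$ with $\mathbf e$ constant. Hence $\delta(w_j)\to0$.

By symmetry we may now write $w_j=U+v_j$, where $\|v_j\|=\delta(w_j)$ and $v_j$ is orthogonal to the tangent space of $\{U_g\}$ at $U$. Taylor's formula, (\ref{A}) and (\ref{EL}) give
\begin{equation}
J_{n_j}(w_j)\le J_*+K\eta-\tfrac12\|v_j\|^2+\tfrac12\mathcal Q(v_j)+o(\|v_j\|^2),
\end{equation}
where $\mathcal Q(v)=a^{-1}\int(4|U|^2|v|^2+8(U\cdot v)^2)-\la U,v\ra^2$.

We may assume $v_j\ne0$. A subsequence of $v_j/\|v_j\|$ converges weakly on compact sets to some $v\in H^1(\RR^d;\RR^N)$ with $\|v\|\le1$. Its components satisfy $v^1\perp\nabla u$ and $v^i\perp u$ for $i\ge2$. By Rellich's theorem and the decay of $u$,
\begin{equation}
\frac{\mathcal Q(v_j)}{\|v_j\|^2}\to\la v^1,Tv^1\ra-\la u,v^1\ra^2+\frac13\sum_{i\ge2}\la v^i,Tv^i\ra
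\le\max\big(\mu_{d+1},\tfrac13\big)<1 .
\end{equation}
This contradicts the choice of $w_j$. \eop

We shall need the moments of $V$ of all orders $k$ in the range
\begin{equation}
n^{2/3}\le k\le n .
\label{range}
\end{equation}
To fix the collective coordinates we use the partition of unity
\begin{equation}
\chi_g(\vp)=\frac{e^{\sqrt k\la U_g,\vp\ra}}{\int_\cM e^{\sqrt k\la U_{g'},\vp\ra}dg'},\qquad\int_\cM\chi_g\,dg=1 .
\end{equation}
Let $\cN_k=k^{\nu/2}k^{2k}e^{kJ_*}$, and
\begin{equation}
\rho_k(\vp)=\cN_k^{-1}\,(V^k\chi_{g_0})(\sqrt k\,U+\vp)\ e^{-\sqrt k\la U,\vp\ra-k\|U\|^2/2}.
\end{equation}
Choose a translation and orthogonal transformation $\tau_g$ which maps $U$ to $U_g$. Using this symmetry, and then the Cameron-Martin formula, we get for every polynomial $O$
\begin{equation}
\EE[O\,V^k]=\cN_k\int_\cM dg\ \EE\big[\rho_k(\vp)\,O(\sqrt k\,U_g+\tau_g\vp)\big].
\label{rep}
\end{equation}

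\begin{prop}
There are $c$ and $K$ such that $\EE|\rho_k|^{1+c}\le K$ for $n$ large and all $k$ in the range (\ref{range}). For $\Ga^\pm$ we have moreover $\EE\rho_n\to2\pi B$.
\end{prop}

\prf We expand
\begin{equation}
V(\vp+h)=\int|Ah|^4+\sum_{j=0}^3V_j(\vp)[h,\ldots,h],
\label{tay}
\end{equation}
where $V_j$ is a symmetric $j$-linear form on $H^1$. By Wick's theorem and (\ref{gam}), the mean square of its Hilbert-Schmidt norm is at most $K(\ell^d\int\Ga^4+\ell^{2d}\sigma^2)\le K\Xi^2$, where
\begin{equation}
\Xi^2=\ell^d\ep^{-1/2}=\ell^dn^{3/5}.
\end{equation}
The essential point is that $\Xi^2/k\to0$, uniformly in the range (\ref{range}).

\medskip\noindent{\bf 1st step: a good set.}
Let $\mathcal G$ be the set of $\vp$ such that:

(a) the Hilbert-Schmidt norms of $V_0,\ldots,V_3$ are at most $K_3\Xi$;

(b) the four quantities $|\la U,\vp\ra|$, $|V_2[U,U]|$, $\|V_3[U,U,\cdot]\|$ and $\sqrt k\,\big|V_3[U,U,U]-a\la U,\vp\ra\big|$ are at most $K_3$;

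(c) the function $g\mapsto\la U_g,\vp\ra$ is bounded by $K_3\ell^{d/2}$ on $\cM$, and its $C^2$ norm on the unit ball around $g_0$ is at most $K_3$.

The quantities in (b) have bounded second moments. For the two middle ones this follows from $\|\Ga\|_{L^2}\le K$, and for the last one from (\ref{EL}). The function in (c) is Gaussian and its derivatives have bounded variances, so the Sobolev inequality on unit cells controls it. By Markov's inequality, $\mathcal G$ has probability as close to $1$ as we wish if $K_3$ is large. We fix $K_3$ so that this probability is at least $1/2$.

Borell's inequality \cite{Bo} then states that, outside an event of probability $e^{-r^2/2}$,
\begin{equation}
\vp=\vp'+h,\qquad\vp'\in\mathcal G,\qquad\|h\|\le r .
\label{dec}
\end{equation}
The first assertion therefore follows if we show, for all $r\ge1$, that (\ref{dec}) implies
\begin{equation}
\log|\rho_k(\vp)|\le(\tfrac12-c)\,r^2+K .
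\label{goal}
\end{equation}
We put $w=U+h/\sqrt k$, so that $\sqrt k\,U+\vp=\sqrt k\,w+\vp'$. Below, $o(1)$ is uniform in $r$, $k$ and $\vp$.

\medskip\noindent{\bf 2nd step: the partition of unity.}
The inverse of $\chi_{g_0}(\sqrt k\,w+\vp')$ is
\begin{equation}
\int_\cM\exp\big(k\la U_g-U,w\ra+\sqrt k\la U_g-U,\vp'\ra\big)\,dg .
\label{chi}
\end{equation}
We restrict this integral to the ball of radius $k^{-1/2}$ around a point $g_1$ with $\|w-U_{g_1}\|=\delta(w)$. All the $U_g$ have the same norm, so the first term in the exponent is maximal at $g_1$, where it equals $\frac12\|h\|^2-\frac k2\delta(w)^2$. On the ball it decreases by at most $K\|w\|\le Kr$.

For the second term, note that $\|U_{g_1}-U\|\le2r/\sqrt k$. If $r\le c\sqrt k$, the ball lies within distance $Kr/\sqrt k\le1$ of $g_0$, and by (c) the term is at most $Kr$ in absolute value. Otherwise it is at most $K\sqrt k\,\ell^{d/2}=o(1)r^2$. Hence
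\begin{equation}
\log\big(k^{-\nu/2}\chi_{g_0}\big)\le-\tfrac12\|h\|^2+\tfrac k2\delta(w)^2+Kr+o(1)r^2 .
\label{chib}
\end{equation}
Note also that $k\,\delta(w)^2\le\|h\|^2\le r^2$.

\medskip\noindent{\bf 3rd step: the interaction.}
Suppose first that $r>M\sqrt k$, with $M\ge1$. By (a) and (\ref{tay}), $|V|\le Kr^4$, with $K$ independent of $M$. With (\ref{chib}) this gives
\begin{equation}
\log|\rho_k|\le k\log(Kr^4/k^2)+K\sqrt k\,r+o(1)r^2 .
\end{equation}
We fix $M$ so large that this is at most $r^2/4$.

Suppose now that $r\le M\sqrt k$. We expand each $V_j(\vp')[\sqrt k\,U+h,\ldots]$ by multilinearity. We use (b) for the three terms $V_3[U,U,U]$, $V_3[U,U,h]$ and $V_2[U,U]$. By (a), each of the other terms is at most $K\Xi\sqrt k\,r^2$. Thus
\begin{equation}
\begin{gathered}
k^{-2}V(\sqrt k\,w+\vp')=\int|Aw|^4+Y,\qquad Y=\frac{a\la U,\vp'\ra}{\sqrt k}+\frac{\mathcal E}k,\\
|\mathcal E|\le Kr+o(1)r^2 .
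\end{gathered}
\end{equation}
In particular $Y=o(1)$, so $k^{-2}|V|\le X(w)+Y$ for $n$ large. By (\ref{EL}), $|a/X(w)-1|\le Kr/\sqrt k$. Concavity of the logarithm now gives
\begin{equation}
k\log(k^{-2}|V|)\le k\log X(w)+\sqrt k\la U,\vp'\ra+Kr+o(1)r^2 .
\end{equation}
The term $\sqrt k\la U,\vp'\ra$ cancels against the Cameron-Martin factor in $\rho_k$. The rest of the exponent of that factor is
\begin{equation}
-\sqrt k\la U,h\ra-\tfrac k2\|U\|^2=-\tfrac k2\|w\|^2+\tfrac12\|h\|^2 .
\end{equation}
Adding (\ref{chib}), and using lemma 4 (with $c\le\frac14$) and $k\eta\le K$, we obtain
\begin{align}
\log|\rho_k|&\le k\big(J_n(w)-J_*\big)+\tfrac k2\delta(w)^2+Kr+o(1)r^2\nonumber\\
&\le(\tfrac12-c)r^2+Kr+o(1)r^2 .
\end{align}
This proves (\ref{goal}), with a smaller $c$.

\medskip\noindent{\bf 4th step: the limit.}
Let $k=n$ and $\Ga=\Ga^\pm$, so that $n\eta\to0$. By (\ref{EL}) and (\ref{tay}),
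\begin{equation}
\frac{V(\sqrt n\,U+\vp)}{an^2}=1+\frac{\la U,\vp\ra}{\sqrt n}+\frac{V_2[U,U]}{an}+\frac{o(1)}n
\end{equation}
in probability. In (\ref{chi}) we take $w=U$ and $\vp'=\vp$. The first term in the exponent is then $-\frac n2\|U_g-U\|^2$, and (c) allows us to apply the ordinary Laplace method. The metric induced by $g\mapsto U_g$ tends to $\beta\,db^2+4\,d\mathbf e^2$. Let $\Pi$ be the orthogonal projection on the tangent space at $U$. We find, in probability,
\begin{equation}
\rho_n=\Big(\frac\beta{2\pi}\Big)^{d/2}\Big(\frac2\pi\Big)^{(N-1)/2}
\exp\Big(\frac{V_2[U,U]}a-\frac{\la U,\vp\ra^2}2-\frac{\|\Pi\vp\|^2}2\Big)+o(1).
\end{equation}

Up to errors which vanish in $L^2$, the variables $\la U,\vp\ra$, $\Pi\vp$ and $V_2[U,U]$ are linear or Wick ordered quadratic functionals of the field $|U|\phi$. The covariance of this field, extended by zero outside the fundamental cube, converges to $uCu$ in Hilbert-Schmidt norm, by (\ref{gam}) and dominated convergence. The three variables therefore converge jointly in law to their analogues on $\RR^d$.

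In the eigenbasis of $T$, with independent standard Gaussian coordinates $\zeta^i_j$ for the $i$-th component, the limit of the exponent is
\begin{equation}
\sum_{j\ge0}\frac{\mu_j}2\big((\zeta^1_j)^2-1\big)-2(\zeta_0^1)^2-\sum_{j=1}^d\frac{(\zeta_j^1)^2}2
+\sum_{i=2}^N\Big[\sum_{j\ge0}\frac{\mu_j}6\big((\zeta^i_j)^2-1\big)-\frac{(\zeta_0^i)^2}2\Big].
\end{equation}
The expectation of its exponential is $\cD_L^{-1/2}\cD_T^{-(N-1)/2}$. By the first assertion the $\rho_n$ are uniformly integrable, so $\EE\rho_n\to2\pi B$. \eop

\section{The thermodynamic limit}

We write $\lesssim$ for an inequality up to a factor $K\ell^K$. By (\ref{rep}), proposition 1 and H\"older's inequality, there is a fixed $\gamma<\infty$ such that, in the range (\ref{range}),
\begin{equation}
|\EE[O\,V^k]|\lesssim\cN_k\ \sup_g\|O(\sqrt k\,U_g+\vp)\|_{L^\gamma}.
\label{hol}
\end{equation}
We shall also use Nelson's hypercontractive bound: $\|P\|_{L^s}\le(s-1)^{m/2}\|P\|_{L^2}$ for $s\ge2$ and a Gaussian polynomial $P$ of degree $m$ \cite{Ja}.

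We have $W(\sqrt n\,U_g+\vp)=n^p\prod_iU_g(f_i)$, up to an error whose $L^\gamma$ norm is $\lesssim n^{p-1/2}$. Moreover $\omega^{-1}\int_\cM\prod_iU_g(f_i)\,dg\to\cW$, and the integrand is integrable in absolute value with a bound $K\omega$. So (\ref{rep}) and proposition 1 give
\begin{equation}
\EE^\pm[WV^n]=\omega\,n^p\cN_n\big(2\pi B\,\cW+o(1)\big),\qquad
\EE^*[WV^n]\le K\omega\,n^p\cN_n .
\label{main}
\end{equation}
It remains to bound the term $R_n$ of lemma 3.

\begin{lemma}
$R_n\le n^{p-c}\cN_n$ for $n$ large.
\end{lemma}

\prf All expectations are $\EE^-$. Since the amplitudes are nonnegative, we may treat the four conditions separately and overcount. We use $\cN_{n-k}\le(K/n^2)^k\cN_n$.

\medskip\noindent{\bf 1st case:} the graph is disconnected.

It splits into two parts. One of them has $k\le n/2$ vertices and an even set $S$ of external legs, with $(k,S)\ne(0,\emptyset)$. Let $W_S=\prod_{i\in S}\phi(f_i)$. The contribution is at most
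\begin{equation}
\sum_{k,S}\binom nk\,\EE[W_SV^k]\ \EE[W_{S^c}V^{n-k}],
\end{equation}
and by (\ref{hol}) the last factor is $\lesssim n^{p-|S|/2}\cN_{n-k}$.

The terms with $k=0$ have $|S|\ge2$, and are $\lesssim n^{p-1}\cN_n$.

For $1\le k<n^{2/3}$, Nelson's bound gives $\EE[W_SV^k]\lesssim(Kk^2\Xi)^k$. The term is then $\lesssim(Kk\Xi/n)^k\,n^p\cN_n$, and $k\Xi/n\lesssim n^{-1/30}$.

For $n^{2/3}\le k\le n/2$ we apply (\ref{hol}) to both factors. Since $\binom nk\le n^nk^{-k}(n-k)^{k-n}$, the term is at most $n^K\binom nk^{-1}\cN_n$. This is smaller than $\cN_n$ times any power of $1/n$.

\medskip\noindent{\bf 2nd case:} the graph contains a sunset.

The contribution is at most $\binom n2\EE[WOV^{n-2}]$, where
\begin{equation}
O=32(N+2)\iint\Ga^-(x-y)^3\wick{\phi(x)\cdot\phi(y)}dx\,dy ,
\end{equation}
the covariance being periodized. By (\ref{gam}), $\int(\Ga^-)^3\le K\log n$, so the norm of $O$ in (\ref{hol}) is $\lesssim n$. The contribution is $\lesssim n^{p+3}\cN_{n-2}\lesssim n^{p-1}\cN_n$.

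\medskip\noindent{\bf 3rd case:} some vertex is distant from vertex $1$.

Let $V_\Lambda$ be the interaction restricted to a cube $\Lambda$. Its norm in (\ref{hol}) is always $\lesssim n^2$. If the center $b$ of the instanton is at distance at least $\ell/64$ from $\Lambda$, then $\sqrt n\,|AU_g|\le K$ on $\Lambda$ by (\ref{A}), and the norm is $\lesssim\Xi$.

The contribution is at most $n\sum\EE[WV_\Lambda V_{\Lambda'}V^{n-2}]$, where the sum is over pairs of distant cubes. For each $b$, one of the two cubes is at distance at least $\ell/64$ from $b$. We get $\lesssim n^{p+3}\,\Xi\,\cN_{n-2}\lesssim n^{p-7/10}\cN_n$.

\medskip\noindent{\bf 4th case:} $p\ge1$ and vertex $1$ is distant from the origin.

The contribution is $\sum\EE[WV_\Lambda V^{n-1}]$, over the cubes distant from that of the origin. Either $b$ is at distance at least $\ell/64$ from $\Lambda$, or it is at such a distance from the origin. In the latter case the factor $\phi(f_1)$ has bounded norm, instead of a norm of order $\sqrt n$. We get $\lesssim(n^p\,\Xi+n^{p+3/2})\cN_{n-1}\lesssim n^{p-1/2}\cN_n$. \eop

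We can now finish the proof of theorem 1. By Stirling's formula,
\begin{equation}
\frac{\cN_n}{n!}=\frac{1+o(1)}{2\pi}\ n!\,a^n\,n^{\nu/2-1}.
\end{equation}
Lemmas 3 and 5 and (\ref{main}) therefore give
\begin{equation}
r_n=B\,n!\,a^nn^{p+\nu/2-1}\big(\cW+o(1)\big),\qquad
r_m^*\le K\,m!\,a^mm^{p+\nu/2-1}.
\end{equation}
The second bound holds for all $m\ge1$, because each $r_m^*$ is finite by lemma 2. We insert it in lemma 1. Since $p+\nu/2-1\ge0$ and $n!/(n-2j)!\ge(n/e)^{2j}$, we find
\begin{equation}
|c_n-r_n|\le K^n+K\,n!\,a^nn^{p+\nu/2-1}\sum_{j\ge1}\Big(\frac Kn\Big)^j
\end{equation}
for $n$ large. The graphs which need a mass renormalization are thus smaller than the main term by a factor $1/n$, and the theorem is proved. \eop

\begin{thebibliography}{99}
\small
\bibitem{AMR} A. Abdesselam, J. Magnen, V. Rivasseau, Bosonic monocluster expansion, Commun. Math. Phys. 229 (2002) 183; arXiv:math-ph/0002053.
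\bibitem{AB} F. Avram, L. Brown, A generalized H\"older inequality and a generalized Szeg\H o theorem, Proc. Amer. Math. Soc. 107 (1989) 687.
\bibitem{BW} C. Bender, T. T. Wu, Anharmonic oscillator II, Phys. Rev. D 7 (1973) 1620.
\bibitem{BE} G. Bianchi, H. Egnell, A note on the Sobolev inequality, J. Funct. Anal. 100 (1991) 18.
\bibitem{Bo} C. Borell, The Brunn-Minkowski inequality in Gauss space, Invent. Math. 30 (1975) 207.
\bibitem{Br} S. Breen, Leading large order asymptotics for $(\phi^4)_2$ perturbation theory, Commun. Math. Phys. 92 (1983) 179.
\bibitem{BLZ} E. Br\'ezin, J. C. Le Guillou, J. Zinn-Justin, Perturbation theory at large order I, Phys. Rev. D 15 (1977) 1544.
\bibitem{BP} E. Br\'ezin, G. Parisi, Critical exponents and large-order behavior of perturbation theory, J. Stat. Phys. 19 (1978) 269.
\bibitem{CR} C. de Calan, V. Rivasseau, The perturbation series for $\phi^4_3$ field theory is divergent, Commun. Math. Phys. 83 (1982) 77.
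\bibitem{EMS} J.-P. Eckmann, J. Magnen, R. S\'en\'eor, Decay properties and Borel summability for the Schwinger functions in $P(\phi)_2$ theories, Commun. Math. Phys. 39 (1975) 251.
\bibitem{ER} R. Ellis, J. Rosen, Asymptotic analysis of Gaussian integrals II, Commun. Math. Phys. 82 (1981) 153.
\bibitem{FR} J. Feldman, V. Rivasseau, Existence of an instanton singularity in $\phi^4_3$ Euclidean field theory, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 44 (1986) 427.
\bibitem{F} H. Finner, A generalization of H\"older's inequality and some probability inequalities, Ann. Probab. 20 (1992) 1893.
\bibitem{HS} E. Harrell, B. Simon, The mathematical theory of resonances whose widths are exponentially small, Duke Math. J. 47 (1980) 845.
\bibitem{J} A. Jaffe, Divergence of perturbation theory for bosons, Commun. Math. Phys. 1 (1965) 127.
\bibitem{Ja} S. Janson, {\em Gaussian Hilbert Spaces}, Cambridge University Press, 1997.
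\bibitem{Kw} M. K. Kwong, Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\RR^n$, Arch. Rational Mech. Anal. 105 (1989) 243.
\bibitem{LZ} J. C. Le Guillou, J. Zinn-Justin, Critical exponents from field theory, Phys. Rev. B 21 (1980) 3976.
\bibitem{Li} P.-L. Lions, The concentration-compactness principle in the calculus of variations. The locally compact case, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 1 (1984) 109 and 223.
\bibitem{L} L. N. Lipatov, Divergence of the perturbation-theory series and the quasi-classical theory, Sov. Phys. JETP 45 (1977) 216.
\bibitem{MR1} J. Magnen, V. Rivasseau, The Lipatov argument for $\phi^4_3$ perturbation theory, Commun. Math. Phys. 102 (1985) 59.
\bibitem{MR2} J. Magnen, V. Rivasseau, Constructive $\phi^4$ field theory without tears, arXiv:0706.2457.
\bibitem{MS} J. Magnen, R. S\'en\'eor, Phase space cell expansion and Borel summability for the Euclidean $\phi^4_3$ theory, Commun. Math. Phys. 56 (1977) 237.
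\bibitem{NW} C. St. J. A. Nash-Williams, Decomposition of finite graphs into forests, J. London Math. Soc. 39 (1964) 12.
\bibitem{R} V. Rivasseau, {\em From Perturbative to Constructive Renormalization}, Princeton University Press, 1991.
\bibitem{Sp} T. Spencer, The Lipatov argument, Commun. Math. Phys. 74 (1980) 273.
\bibitem{W} M. Weinstein, Modulational stability of ground states of nonlinear Schr\"odinger equations, SIAM J. Math. Anal. 16 (1985) 472.
\end{thebibliography}

\end{document}
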